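\documentclass[11pt]{article}

\usepackage[top=1in, bottom=1.25in, left=0.9in, right=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\P}{\operatorname{\mathbb{P}}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\AT}{\mathsf{C}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

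\title{Uniqueness and log-Sobolev inequalities in the\\ high-temperature phase of the Edwards--Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the nearest-neighbor Edwards--Anderson spin glass in dimension $d\ge2$. At every temperature above the Bethe temperature, we prove that the Gibbs measure is almost surely unique, and that the log-Sobolev constant and the worst-case mixing time of Glauber dynamics on the torus of side $n$ are at most $\exp\{(\log n)^{1-1/d+o(1)}\}$. The main step is a general theorem: if the influence of boundary conditions chosen independently of the disorder decays faster than any power, uniformly down to a given temperature, then so does the influence of all boundary conditions. It follows that the static and dynamic high-temperature phases coincide. Below the critical temperature of the ferromagnet we prove matching lower bounds. This establishes the relaxation law $\exp\{-(\log t)^{d/(d-1)+o(1)}\}$ predicted by Randeria, Sethna and Palmer, for $\pm1$ and Gaussian couplings, on an explicit interval of temperatures in every dimension.
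\end{abstract}

\section{Introduction and main result}
\label{sec:1}

Fix $d\ge2$. The Edwards--Anderson model on the torus $\T_n=(\Z/n\Z)^d$ is the random probability measure
\begin{equation}\label{eq:ea}
\mu(\sigma)=\frac1Z\exp\Big\{\beta\sum_{e}J_e\sigma_e+\sum_x h_x\sigma_x\Big\}\,,\qquad \sigma\in\{-1,+1\}^{\T_n}\,,
\end{equation}
where $e=\{x,y\}$ runs over nearest-neighbor edges and $\sigma_e=\sigma_x\sigma_y$. The couplings $(J_e)$ and the fields $(h_x)$ are two independent i.i.d.\ families with $\E e^{c(J^2+h^2)}<\infty$ for some $c>0$. The main examples have $h=0$ and $J$ either standard Gaussian or uniform on $\{-1,+1\}$.

We want to bound the covariance matrix $\cov(\mu)$ and, more generally, the smallest constant $\AT(\mu)$ such that
\begin{equation}\label{eq:at}
\Ent_\mu f\le \AT(\mu)\sum_x\mu\big(\Ent_x f\big)\qquad\text{for all }f\ge0\,.
\end{equation}
Here $\Ent_\mu f=\mu(f\log f)-\mu(f)\log\mu(f)$, and $\Ent_A$ is the same functional for the conditional law given the spins outside $A$. Inequality~\eqref{eq:at} implies the Poincar\'e and modified log-Sobolev inequalities with constant $\AT(\mu)$~\cite[Proposition 1.1]{CMT}. By the two-point inequality, it also implies the log-Sobolev inequality for the discrete gradient. These inequalities govern the Glauber dynamics $(X_t)$, in which each spin is resampled from its conditional law at rate one. We write $\tmix$ for the total-variation mixing time from the worst initial state.

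For the Sherrington--Kirkpatrick model, El Alaoui and Gaitonde~\cite{EG} bounded $\E\|\cov(\mu)\|_{\op}$ in the whole high-temperature phase, as a step towards functional inequalities in that phase. A spectral gap has since been obtained in~\cite{OAI}. On the lattice, even uniqueness of the Gibbs measure is poorly understood. To our knowledge, the available proofs rest on percolation or on comparison with a ferromagnet~\cite{FI,Newman,DG}, and in the main examples they stop at $\beta$ of order $1/d$. The spin glass transition is expected near the mean-field value $1/\sqrt{2d}$ when $d$ is large. Our main result reaches this value in every dimension.

Let $\kappa\le 2d-1$ be the connective constant of $\Z^d$. When the Gibbs measure on $\Z^d$ is unique, let $q(t)=\E\cov\big(X_0(0),X_t(0)\big)$ be the disorder-averaged autocorrelation of the spin at the origin under the stationary dynamics on $\Z^d$.

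\begin{theorem}\label{thm:main}
Suppose that $J$ is symmetric and
\begin{equation}\label{eq:bethe}
\kappa\,\E\tanh^2(\beta J)<1\,.
\end{equation}
More generally, let $J$ be arbitrary and suppose that $\beta<\beta_*$, with $\beta_*$ defined in~\eqref{eq:betastar} below. Then:
\begin{itemize}
\item Almost surely there is exactly one Gibbs measure on $\Z^d$.
\item With probability tending to one as $n\to\infty$,
\[
\max\big\{\AT(\mu),\tmix\big\}\le\exp\big\{(\log n)^{1-1/d+o(1)}\big\}\qquad\text{and}\qquad\|\cov(\mu)\|_{\op}\le(\log n)^{1+o(1)}\,.
\]
\item As $t\to\infty$, $q(t)\le\exp\{-(\log t)^{d/(d-1)-o(1)}\}$.
\end{itemize}
\end{theorem}

In contrast with the mean-field case, the bounds have to grow with $n$, because the torus contains small unfrustrated regions. All the exponents above are sharp. Let $\beta_c$ be the critical inverse temperature of the Ising ferromagnet on $\Z^d$.

\begin{theorem}\label{thm:lower}
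Suppose that $h=0$, $J$ is symmetric, $\beta<\beta_*$ and $\P(\beta J>\beta_c)>0$.
\begin{itemize}
\item With probability tending to one as $n\to\infty$,
\[
\min\big\{\AT(\mu),\tmix\big\}\ge\exp\big\{(\log n)^{1-1/d-o(1)}\big\}\qquad\text{and}\qquad\|\cov(\mu)\|_{\op}\ge(\log n)^{1-o(1)}\,.
\]
\item As $t\to\infty$, $q(t)\ge\exp\{-(\log t)^{d/(d-1)+o(1)}\}$.
\end{itemize}
\end{theorem}

For Gaussian couplings both theorems apply whenever $0<\beta\le(2d-1)^{-1/2}$. For $\pm1$ couplings both apply whenever $\tanh\beta_c<\tanh\beta<(2d-1)^{-1/2}$. This interval contains $[0.45,0.65]$ when $d=2$. It is nonempty for $d\ge3$ as well, since the infrared bound~\cite{FSS} gives $\beta_c\le0.76/d$. The resulting law for $q(t)$ was predicted by Randeria, Sethna and Palmer~\cite{RSP}. We prove Theorem~\ref{thm:lower} in Section~\ref{sec:lower}.

Theorem~\ref{thm:main} comes from a comparison of two kinds of boundary conditions. Let $\Lambda_\ell(x)$ be the sup-norm ball of radius $\ell$ around $x$, and let $\Lambda_\ell=\Lambda_\ell(0)$. For a finite set $A$ with outer boundary $\partial A$, let $\mu_A^\tau$ and $Z_A^\tau$ be the Gibbs measure and partition function with boundary condition $\tau\in\{-1,+1\}^{\partial A}$. A \emph{boundary weight} is a nonzero function $W\ge0$ of $\tau$. It defines the probability measure
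\[
\mu_A^W(\sigma,\tau)\,\propto\,W(\tau)\,Z_A^\tau\,\mu_A^\tau(\sigma)\,.
\]
Fixed and free boundary conditions are special cases. Writing $\|\cdot\|_A$ for the total-variation distance between marginals on $A$, we set
\[
\eps_\beta(\ell)=\sup_W\,\E\,\big\|\mu^W_{\Lambda_{2\ell}}-\mu^+_{\Lambda_{2\ell}}\big\|_{\Lambda_\ell}\,,\qquad
\eps^*_\beta(\ell)=\E\,\sup_W\,\big\|\mu^W_{\Lambda_{2\ell}}-\mu^+_{\Lambda_{2\ell}}\big\|_{\Lambda_\ell}\,.
\]
The boundary is chosen before the disorder in $\eps_\beta$ and after it in $\eps_\beta^*$. The notation $O(\ell^{-\infty})$ means $O(\ell^{-p})$ for every $p$. We define the high-temperature phase through the smaller quantity:
\begin{equation}\label{eq:betastar}
\beta_*=\sup\Big\{\beta_0\ge0\,:\,\sup_{0\le\beta\le\beta_0}\eps_\beta(\ell)=O(\ell^{-\infty})\Big\}\,.
\end{equation}

\begin{theorem}\label{thm:equiv}
For every $\beta_0>0$ the following statements, each required to hold uniformly in $\beta\in[0,\beta_0]$, are equivalent.
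\begin{enumerate}[label=\textup{(\alph*)}]
\item $\eps_\beta(\ell)=O(\ell^{-\infty})$.
\item $\eps^*_\beta(\ell)=O(\ell^{-\infty})$.
\item For every $\eta>0$ there is $C_\eta<\infty$ such that for all $n\ge3$ and $k\ge C_\eta\log n$, with probability at least $1-e^{-k}$,
\[
\AT(\mu)\le\exp\big\{k^{1-1/d+\eta}\big\}\qquad\text{and}\qquad\|\cov(\mu)\|_{\op}\le k^{1+\eta}\,.
\]
\item $\P(\tmix>\sqrt n\,)=O(n^{-\infty})$.
\end{enumerate}
\end{theorem}

Thus $\beta_*$ is also the first inverse temperature at which fast mixing, in the sense of (d), breaks down. No symmetry or monotonicity is assumed. The advantage of (a) is that it lets us exploit cancellations between the signs of the couplings. A short computation in Section~\ref{sec:bethe} gives the following.

\begin{proposition}\label{prop:bethe}
If $J$ is symmetric and~\eqref{eq:bethe} holds, then $\beta<\beta_*$.
\end{proposition}

Theorem~\ref{thm:main} now follows with the help of two standard facts. First, relative entropy decays along the dynamics at rate at least $1/\AT(\mu)$, and $\log(1/\min\mu)\le n^{d+1}$ with probability $1-O(n^{-\infty})$. On that event Pinsker's inequality gives
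\begin{equation}\label{eq:tmix}
\tmix\le\AT(\mu)\log(8n^{d+1})\,.
\end{equation}
Second, run two copies of the dynamics with the same clocks and the same uniform variables. A disagreement can travel a distance $j$ only along a path of $j$ sites whose clocks ring in order. The probability that such a path ends at a given site by time $t$ is at most
\begin{equation}\label{eq:speed}
(2dt)^j/j!\le3^{-j}\qquad\text{for }t\le j/(20d)\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:bethe} we may assume $\beta<\beta_*$, so (b) and (c) hold at $\beta$. By (b), $\max_\tau\|\mu^\tau_{\Lambda_{2\ell}}-\mu^+_{\Lambda_{2\ell}}\|_{\Lambda_\ell}\to0$ almost surely. On $\Lambda_{2\ell}$ every Gibbs measure is a mixture of the $\mu^\tau_{\Lambda_{2\ell}}$, so there is only one Gibbs measure $\mu_\infty$. The second claim follows from~\eqref{eq:tmix} and (c) with $k=C_\eta\log n$.

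For the third claim, take $n=10j$ and use the same disorder around $\Lambda_{2j}$ on $\T_n$ and on $\Z^d$. Then $\E\|\mu-\mu_\infty\|_{\Lambda_j}\le2\eps^*_\beta(j)$. For $t\le j/(20d)$, the bound~\eqref{eq:speed} and the Poincar\'e inequality on the torus give
\[
q(t)\le\E e^{-t/\AT(\mu)}+O(1/j)\,.
\]
Fix $\eta<1/d$, let $k=(\frac12\log t)^{1/(1-1/d+\eta)}$, and let $j$ be the largest integer with $C_\eta\log(10j)\le k$. For large $t$ we have $j\ge20dt$, and (c) yields $q(t)\le e^{-\sqrt t}+e^{-k}+O(e^{-k/C_\eta})$. Since $\eta$ is arbitrary, this is the claim.
\end{proof}

\section{Boundary conditions and related work}
\label{sec:2}

Statements (a) and (b) are quantitative forms of \emph{weak} and \emph{strong} uniqueness, a distinction familiar from work on long-range spin glasses~\cite{vEF,FZ}. Arguments that use the signs of the couplings naturally give the weak form, and in general the two are different. Gandolfi, Newman and Stein~\cite{GNS} showed that long-range spin glasses with square-summable, non-summable couplings have uncountably many Gibbs states at every temperature. Campanino and van Enter~\cite{CvE} found a nearest-neighbor model in which all fixed boundary conditions select the same state, although other states exist. A union bound cannot lead from (a) to (b), as there are $\exp(c\ell^{d-1})$ boundary conditions.

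We proceed differently. We raise the inverse temperature from $0$ to $\beta$ one edge at a time, and resample a box around the edge after each step. This represents $\mu$ exactly as a local function of independent variables, reweighted by local factors. Under (a) these factors are very close to one, except at rare defects. Two observations then show that no boundary condition can force defects deep inside a box. First, if we reward defects far from a site $x$, then the reward acts near $x$ as a boundary weight that is independent of the nearby disorder. So (a) controls an exponential moment of the number of defects. Second, this moment implies that the relative entropy inside a box is bounded by a multiple of the relative entropy in a thin shell around it. The relative entropy therefore decays exponentially towards the center. Once (b) is known, we use the same representation again. The factors are now uniformly small outside a sparse set, and (c) follows from a perturbative criterion.

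The reweighting is annealed importance sampling~\cite{Neal}, and the shell iteration is an entropic version of Widman's hole-filling argument~\cite{Widman}. Ma, Khemani and Sang~\cite{MKS} use local circuits along a path of Gibbs states to compare thermal phases. For systems without disorder, Yin and Khemani~\cite{YK} recently deduced a spectral gap from worst-case correlation decay along such a path. Their theorem is the closest analogue of our implication (b)$\Rightarrow$(c).

Relaxation in the Griffiths phase was studied by Guionnet and Zegarli\'nski~\cite{GZ} and by Cesi, Maes and Martinelli~\cite{CMM1}; see also~\cite{ACCMM}. The exponents in Theorem~\ref{thm:main} already appear in~\cite{CMM1}, with more precise corrections, under a strong spatial mixing hypothesis that is uniform over boundary conditions. For $d=2$, a hypothesis of type (b) is known to suffice~\cite{vdB,CMM2}. For the ferromagnetic random field model, El Alaoui, Eldan, Gheissari and Piana~\cite{EEGP} proved a weak Poincar\'e inequality under a hypothesis of type (b), and a gap bound of the form (c) under strong spatial mixing. Theorem~\ref{thm:lower} follows the rare-region argument of~\cite{RSP,DRS}, with an additional averaging step that avoids the need for vanishing couplings.

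We expect $\beta_*$ to be the point at which the spin glass susceptibility diverges, and to be infinite for the planar spin glass. We prove neither statement. The explicit condition~\eqref{eq:bethe} should be sharp only in the limit $d\to\infty$.

\section{Proof of Theorem~\ref{thm:equiv}}
\label{sec:proof}

The implication (b)$\Rightarrow$(a) is trivial. We prove (a)$\Rightarrow$(b)$\Rightarrow$(c)$\Rightarrow$(d)$\Rightarrow$(b). Constants $C$ may depend on $d$, $\beta_0$, the law of the disorder and the parameters $p,\eta$ below. They do not depend on $\beta\le\beta_0$. The scale $\ell$ is always large in terms of the same quantities.

Let $\cE(A)$ be the set of edges with at least one endpoint in $A$, and let $\omega_A=\big((J_e)_{e\in\cE(A)},(h_x)_{x\in A}\big)$. Summing over the spins outside $A\cup\partial A$ gives the following fact.
\begin{itemize}
\item[($\star$)] Let $\nu$ be proportional to $g\mu$, or to $g\mu_B^W$ with $B\supseteq A$ and $W$ deterministic. If $g>0$ depends neither on the spins in $A$ nor on $\omega_A$, then the marginal of $\nu$ on $A\cup\partial A$ is $\mu_A^{W'}$ for a weight $W'$ independent of $\omega_A$.
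\end{itemize}
This remains true when the inverse temperature varies from edge to edge.

\paragraph{Typical boundary conditions:}
Put $D_\ell(\tau)=\|\mu^\tau_{\Lambda_{2\ell}}-\mu^+_{\Lambda_{2\ell}}\|_{\Lambda_\ell}$. By convexity, $\eps_\beta^*(\ell)=\E\max_\tau D_\ell(\tau)$. We first treat boundary conditions drawn from the Gibbs measure, using the invariance of Poisson--Dirichlet weights.

\begin{lemma}\label{lem:typical}
Under \textup{(a)}, $\sup_W\E\mu^W_{\Lambda_{2\ell}}(D_\ell)=O(\ell^{-\infty})$.
\end{lemma}
\begin{proof}
We drop the subscripts $\Lambda_{2\ell}$ and $\Lambda_\ell$. Let $\alpha=1-\ell^{-d}$. Let $\{(x_i,\tau_i)\}$ be a Poisson process, independent of the disorder, with intensity $\alpha x^{-1-\alpha}\rmd x\otimes W$. Define the boundary weight $W'(\tau)=\sum_{i:\tau_i=\tau}x_i$. Write $\E'$ for expectation over this process and set $X=\E'\|\mu^{W'}-\mu^+\|$. Then $\E X\le\eps_\beta(\ell)$.

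Given the disorder, the points $(x_iZ^{\tau_i},\tau_i)$ form a Poisson process with intensity $\alpha x^{-1-\alpha}\rmd x\otimes W(\tau)(Z^\tau)^\alpha$. After relabeling, we therefore have $\mu^{W'}=\sum_iw_i\mu^{\tau_i}$. Here $w_1\ge w_2\ge\cdots$ has the Poisson--Dirichlet law with parameter $\alpha$, and the $\tau_i$ are independent of $(w_i)$ and i.i.d.\ with law $\pi(\tau)\propto W(\tau)(Z^\tau)^\alpha$. Moreover $\E'w_1\ge\E'\sum_iw_i^2=1-\alpha$; see~\cite{PY}. Replacing $\tau_1$ by an independent copy, and using Jensen's inequality, we get respectively
\[
(1-\alpha)\sum_{\tau,\tau'}\pi(\tau)\pi(\tau')\|\mu^\tau-\mu^{\tau'}\|\le2X\,,\qquad\Big\|\sum_\tau\pi(\tau)\mu^\tau-\mu^+\Big\|\le X\,.
\]
Hence $\pi(D_\ell)\le3\ell^dX$. The law of $\tau$ under $\mu^W$ is proportional to $\pi(\tau)(Z^\tau)^{1-\alpha}$. There are $O(\ell^{d-1})$ boundary edges, so $\max_{\tau,\tau'}\log(Z^\tau/Z^{\tau'})\le\ell^d$ with probability $1-O(\ell^{-\infty})$. On this event $\mu^W(D_\ell)\le e\,\pi(D_\ell)$.
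\end{proof}

\paragraph{Cooling one edge:}
Fix an integer $p\ge1$. Let $r=2\cdot4^p\ell$, $B=\Lambda_r$ and $0\le\delta\le\ell^{-d-3}$. Let $\tilde\mu$ be the model in which each edge $f$ has a deterministic inverse temperature $\beta_f$, with $|\beta_f-\beta|\le\delta$ for some $\beta\in[0,\beta_0]$. For an edge $e$ containing the origin, define
\begin{equation}\label{eq:U}
U(\tau)=\log\frac{\tilde\mu_B^\tau\big(\exp(\delta J_e\sigma_e)\big)}{\tilde\mu_B^+\big(\exp(\delta J_e\sigma_e)\big)}\,,\qquad\text{so that}\quad\|U\|_\infty\le2\delta|J_e|\,.
\end{equation}

\begin{lemma}\label{lem:edge}
Under \textup{(a)}, $\sup_W\E\tilde\mu_B^W(|U|)\le C\ell^{-p}$. Under \textup{(b)}, $\E\|U\|_\infty\le C\ell^{-p}$.
\end{lemma}
\begin{proof}
We work on the event that $|J_f|\le\ell$ for all $f\in\cE(B)$. Its complement contributes $O(\ell^{-\infty})$, by~\eqref{eq:U} and Cauchy--Schwarz. On this event $\sum_{f\in\cE(B)}\delta|J_f|\le1/\ell$.

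For $1\le i\le p$ let $\ell_i=4^i\ell$. Let $V_i$ be the sum of $(\beta_f-\beta)J_f\sigma_f$ over the edges $f\in\cE(\Lambda_{2\ell_i})$ that are not contained in $\Lambda_{\ell_i}$. These $p$ sets of edges are disjoint. Let $V_0$ be the same sum over the remaining edges of $\cE(B)$. For $t\in[0,1]^p$, let $c^\tau(t)$ be the mean of $\sigma_e$ under $\mu_B^\tau$ tilted by $\exp(V_0+\sum_it_iV_i)$.

Suppose that $t_i=0$. The exponent of the tilt is then $V'+V''$, where $V'$ depends on the spins in $\Lambda_{\ell_i}$, $V''$ depends on the spins outside $\Lambda_{2\ell_i}$, and $|V'|+|V''|\le1$. Given the spins $\zeta$ outside $\Lambda_{2\ell_i}$, the tilted mean of $\sigma_e$ is
\[
\mu^\zeta_{\Lambda_{2\ell_i}}\big(\sigma_ee^{V'}\big)\Big/\mu^\zeta_{\Lambda_{2\ell_i}}\big(e^{V'}\big)\,.
\]
This is within $CD_{\ell_i}(\zeta)$ of its value at $\zeta=+$. The tilted law of $\zeta$ has density at most $e^2$ with respect to its law under $\mu_B^\tau$. Therefore
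\[
|c^\tau(t)-c^+(t)|\le C\big(\mu_B^\tau(D_{\ell_i})+\mu_B^+(D_{\ell_i})\big)\qquad\text{if }t_i=0\,.
\]
The alternating sum of $c^\tau$ over the vertices of $[0,1]^p$ is the integral of $\partial_1\cdots\partial_pc^\tau$. This derivative is a joint cumulant of $\sigma_e,V_1,\dots,V_p$, so its absolute value is at most $C\ell^{-p}$. Every vertex other than $\mathbf 1=(1,\dots,1)$ has a zero coordinate. Thus
\[
|U(\tau)|\le|c^\tau(\mathbf 1)-c^+(\mathbf 1)|\le C\ell^{-p}+C\sum_{i=1}^p\big(\mu_B^\tau(D_{\ell_i})+\mu_B^+(D_{\ell_i})\big)\,.
\]
The first inequality holds because $c\mapsto\log(1+c\tanh(\delta J_e))$ is $1$-Lipschitz on $[-1,1]$. The claim under (b) is now immediate. Under (a), use $\tilde\mu_B^W\le e^2\mu_B^W$, then ($\star$) and Lemma~\ref{lem:typical}.
\end{proof}

\paragraph{The annealing representation:}
Keep $p$ and $r$ as above, and set
\[
L=\ell^{2d+5}\,,\qquad M=L\,(9L)^d\,,\qquad s=\lceil\beta_0\ell^{d+3}\rceil\,,\qquad\delta=\beta/s\,.
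\]
Note that $L$ and $M$ do not depend on $p$. Let $n\ge20L$. We call $x$ the \emph{root} of the $d$ edges that leave $x$ in a positive direction, and for such an edge $e$ we put $B_e=\Lambda_r(x)$. Color the edges of $\T_n$ greedily with $C\ell^d$ colors, so that the sets $B_e\cup\partial B_e$ are disjoint within each color.

Start with inverse temperature zero on every edge. Sweep $s$ times through the edges, color by color, and raise the inverse temperature of the current edge by $\delta$. This gives Gibbs measures $\mu_0,\mu_1,\dots,\mu_T=\mu$, where $T=dsn^d\le Ln^d$ and $\mu_0$ is a product measure. Consider the Markov chain with $\sigma^0\sim\mu_0$ in which step $a$, with current edge $e$, obtains $\sigma^a$ from $\sigma^{a-1}$ by resampling $B_e$ under $\mu_a$. Let $U_a$ be the function~\eqref{eq:U} for the edge $e$, the box $B_e$ and the model $\mu_{a-1}$, evaluated at the restriction of $\sigma^{a-1}$ to $\partial B_e$.

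We realize each step by an independent random table, which lists an independent sample in $B_e$ for each boundary condition. Let $\xi_x$ consist of $\sigma^0_x$ and the tables of all steps rooted at $x$. For fixed disorder, the law $P$ of $\xi=(\xi_x)$ is a strictly positive product measure on a finite set, and the whole path is a function of $\xi$. The steps of one color in one sweep carry information a distance at most $2r+2$. All steps together carry it a distance at most $C\ell^{2d+4}$. So $\sigma^a_y$ depends only on the coordinates of $\xi$ in $\Lambda_{L/2}(y)$. The functions
\[
\Phi_x=\sum_{a\text{ rooted at }x}U_a\,,\qquad N_x=\sum_{a\text{ rooted at }x}|U_a|
\]
then depend only on the coordinates in $\Lambda_L(x)$. Put $\Phi=\sum_x\Phi_x$ and $N=\sum_xN_x$. Define probability measures $Q_a\propto e^{U_1+\dots+U_a}P$, and let $Q=Q_T\propto e^\Phi P$.

\begin{lemma}\label{lem:ais}
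Under $Q_a$, the configuration $\sigma^a$ has law $\mu_a$. Under $Q$, the reversed path $\sigma^T,\dots,\sigma^0$ is the Markov chain that starts from $\mu$ and obtains $\sigma^{a-1}$ from $\sigma^a$ by resampling $B_e$ under $\mu_{a-1}$.
\end{lemma}
\begin{proof}
Let $\mathcal K_a$ and $\mathcal K_a'$ be the kernels that resample $B_e$ under $\mu_a$ and $\mu_{a-1}$. Outside $B_e$, the marginal of $\mu_a$ is proportional to $e^{U_a}$ times that of $\mu_{a-1}$. Hence, for a constant $c_a$,
\[
\mu_{a-1}(\sigma)\,e^{U_a(\sigma)}\,\mathcal K_a(\sigma,\sigma')=c_a\,\mu_a(\sigma')\,\mathcal K_a'(\sigma',\sigma)\,.
\]
Multiplying these identities along the path proves both claims.
\end{proof}

\paragraph{An exponential moment:}
Let $\mathcal G$ be the event that $|J_e|\le\ell$ for every edge of $\T_n$. On $\mathcal G$ we have $|U_a|\le1$ and $|\Phi_x|\le N_x\le2d\beta_0\ell\le L$. We also fix a partition of $\T_n$ into $M/L=(9L)^d$ \emph{classes}, possibly empty, such that distinct sites of one class are at distance more than $4L$.

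\begin{lemma}\label{lem:stable}
Under \textup{(a)} there is a random variable $\gamma\ge0$ with $\E\gamma\le CL^2n^{2d}\ell^{-p}$ such that, on $\mathcal G$,
\begin{equation}\label{eq:stable}
P(N)\le\gamma\qquad\text{and}\qquad\log P\big(e^{\Phi+N/M}\big)\le\gamma\,.
\end{equation}
\end{lemma}
\begin{proof}
Let $u=\sum_aQ_{a-1}(|U_a|)=\sum_a\mu_{a-1}(|U_a|)$. By ($\star$) and Lemma~\ref{lem:edge}, $\E u\le CT\ell^{-p}$. On $\mathcal G$, the total-variation distance between $Q_{a-1}$ and $Q_a$ is at most $CQ_{a-1}(|U_a|)$. So any two of $P=Q_0,\dots,Q_T=Q$ are within distance $Cu$, and
\begin{equation}\label{eq:first}
P(N)+Q(N)\le CTu\,,\qquad\log P(e^\Phi)=\sum_a\log Q_{a-1}(e^{U_a})\le2u\,.
\end{equation}

It remains to bound $\log Q(e^{N/M})$. For every realization of the disorder, define
\[
\bar N_x=\min\{N_x/L,1\}\,,\qquad g_x(\sigma)=Q\big(e^{\bar N_x}\,\big|\,\sigma^T=\sigma\big)\in[1,e]\,.
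\]
The reversed chain of Lemma~\ref{lem:ais} can also be realized by independent tables, and it has the same range as the forward chain. Consequently $g_x$ depends only on the spins in $\Lambda_L(x)$ and on $\omega_{\Lambda_L(x)}$. For the same reason, the variables $\bar N_x$ with $x$ in one class $Y$ are conditionally independent given $\sigma^T$. Order $Y$ and define the probability measures $\nu_x\propto\mu\prod_{y\in Y,\,y<x}g_y$. Then
\[
\log Q\Big(\prod_{x\in Y}e^{\bar N_x}\Big)=\log\mu\Big(\prod_{x\in Y}g_x\Big)=\sum_{x\in Y}\log\nu_x(g_x)\le\sum_{x\in Y}\Big(2Q(N_x)+2\|\nu_x-\mu\|_{\Lambda_L(x)}\Big)\,.
\]
For $y\ne x$ in $Y$, the factor $g_y$ involves neither the spins in $\Lambda_{2L}(x)$ nor $\omega_{\Lambda_{2L}(x)}$. So ($\star$) applies to both $\nu_x$ and $\mu$, and
\[
\E\|\nu_x-\mu\|_{\Lambda_L(x)}\le2\eps_\beta(L)\le C\ell^{-p}\,.
\]
On $\mathcal G$ we have $N/M=(L/M)\sum_x\bar N_x$. H\"older's inequality over the $M/L$ classes, together with~\eqref{eq:first}, gives~\eqref{eq:stable} with $\gamma=CTu+2\sum_x\|\nu_x-\mu\|_{\Lambda_L(x)}$.
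\end{proof}

\paragraph{Arbitrary boundary conditions:}
The next lemma is deterministic, so the function $F$ in it may depend on all of the disorder.

\begin{lemma}\label{lem:hole}
Assume that $\mathcal G$ and~\eqref{eq:stable} hold. Let $R<n/2$, and let $\nu\propto Fe^\Phi P$, where $F\ge0$ depends only on the coordinates of $\xi$ outside $\Lambda_R$. Write $K(A)=\KL(\nu_A\,|\,P_A)$ for the relative entropy of the marginals on $A$. If $i,j\ge0$ are integers with $j+4Li\le R$, then
\[
K(\Lambda_j)\le14M\gamma+2Ln^d\exp\big\{-i/(6M^2)\big\}\,.
\]
\end{lemma}
\begin{proof}
Since $P$ is a product measure, $K$ is increasing and superadditive on disjoint sets. Fix $2L\le\rho\le R-2L$, and let $A=\Lambda_\rho$ and $H=\Lambda_{\rho+2L}\setminus\Lambda_{\rho-2L}$. Call a site $x$ \emph{inner} if $\Lambda_L(x)\subseteq A$, \emph{outer} if $\Lambda_L(x)\subseteq A^c$, and \emph{crossing} otherwise. Let $\Phi_{\rm in}$ be the sum of $\Phi_x$ over inner sites, and let $N_{\rm cr}$ be the sum of $N_x$ over crossing sites. We compare $\nu$ with the two measures
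\[
\nu'=P_A\otimes\nu_{A^c}\,,\qquad\nu''=\nu_A\otimes P_{A^c}\,.
\]

Under $P$ the variables $N_x$ of one class are independent. By H\"older's inequality,
\[
\log P\big(e^{N_{\rm cr}/M}\big)\le\frac LM\sum_x\log P\big(e^{N_x/L}\big)\le\frac{2\gamma}M\,.
\]
The function $N_{\rm cr}$ depends only on the coordinates in $H$. On $H$, each of $\nu,\nu',\nu''$ has relative entropy at most $K(H)$. The variational formula for relative entropy therefore gives
\begin{equation}\label{eq:cross}
\max\big\{\nu(N_{\rm cr}),\nu'(N_{\rm cr}),\nu''(N_{\rm cr})\big\}\le\Gamma:=MK(H)+2\gamma\,.
\end{equation}

The measures $\nu$ and $\nu'$ agree on $A^c$, so $\log F$ has the same mean under both. The inequality $\KL(\nu'\,|\,\nu)\ge0$ then reads $K(A^c)-\nu'(\Phi)\ge K(\T_n)-\nu(\Phi)$. The outer terms cancel in $\nu(\Phi)-\nu'(\Phi)$, and $\nu'(\Phi_{\rm in})=P(\Phi_{\rm in})\ge-\gamma$. By superadditivity and~\eqref{eq:cross},
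\begin{equation}\label{eq:one}
K(A)\le\nu(\Phi)-\nu'(\Phi)\le\nu(\Phi_{\rm in})+\gamma+2\Gamma\,.
\end{equation}
Next, the variational formula and~\eqref{eq:stable} give $\nu''(\Phi+N/M)\le K(A)+\gamma$. We have $N\ge\Phi_{\rm in}$, and the sum of the outer terms of $\Phi$ has mean at least $-\gamma$ under $\nu''$. Hence
\begin{equation}\label{eq:two}
(1+1/M)\,\nu(\Phi_{\rm in})\le K(A)+2\gamma+\Gamma\,.
\end{equation}
Multiplying~\eqref{eq:one} by $1+1/M\le2$ and inserting~\eqref{eq:two}, we find $K(A)\le M(5\Gamma+4\gamma)=5M^2K(H)+14M\gamma$. By monotonicity and superadditivity,
\[
K(\Lambda_{\rho-2L})\le5M^2\big(K(\Lambda_{\rho+2L})-K(\Lambda_{\rho-2L})\big)+14M\gamma\,,
\]
which rearranges to
\[
K(\Lambda_{\rho-2L})-14M\gamma\le\frac{5M^2}{1+5M^2}\,\big(K(\Lambda_{\rho+2L})-14M\gamma\big)\,.
\]
Given the coordinates outside $\Lambda_R$, the density of $\nu$ with respect to $P$ is at most $e^{2\|\Phi\|_\infty}$. Thus $K(\Lambda_R)\le2Ln^d$, and $i$ iterations of the last display finish the proof.
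\end{proof}

\begin{proof}[Proof of \textup{(a)}$\Rightarrow$\textup{(b)}]
Given a large $j$, let $n=10j$ and let $\ell$ be the largest integer with $L^{2d+7}\le j$. For a boundary condition $\tau$ on $\partial\Lambda_{2j}$, let $F$ be the indicator that $\sigma^T$ agrees with $\tau$. It depends only on the coordinates outside $\Lambda_{2j-L}$. By Lemma~\ref{lem:ais}, the restriction of $\sigma^T$ to $\Lambda_{2j}$ has law $\mu^\tau_{\Lambda_{2j}}$ under $\nu\propto Fe^\Phi P$. Its restriction to $\Lambda_j$ is a function of the coordinates in $\Lambda_{j+L}$.

Apply Lemma~\ref{lem:hole} to $\Lambda_{j+L}$, with $R=2j-L$ and $i=\lfloor(j-2L)/(4L)\rfloor\ge6M^2L$. By Pinsker's inequality, on $\mathcal G$ every $\mu^\tau_{\Lambda_{2j}}$ is within $(14M\gamma+2Ln^de^{-L})^{1/2}$ on $\Lambda_j$ of the law of $\sigma^T$ under $P$. That law does not depend on $\tau$. Lemma~\ref{lem:stable} now gives
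\[
\eps^*_\beta(j)\le\P(\mathcal G^c)+2\big(14M\E\gamma+2Ln^de^{-L}\big)^{1/2}\le C\ell^{\,c_d-p/2}\,,
\]
where $c_d$ depends only on $d$. Since $j$ is comparable to a fixed power of $\ell$ and $p$ is arbitrary, (b) follows.
\end{proof}

\paragraph{The entropy inequality:}
We need two more tools. The first is a special case of~\cite[Theorem 2.1]{CMT}.

\begin{lemma}[Caputo, Menz and Tetali]\label{lem:cmt}
There is an absolute constant $c_0>0$ with the following property. Let $Q$ be a strictly positive probability measure on a finite product space. Suppose that changing coordinate $b$ changes each conditional probability of coordinate $b'\ne b$, given all the others, by a factor of at most $e^{\lambda_{bb'}}$. If $\lambda$ is symmetric and $\max_b\sum_{b'\ne b}\lambda_{bb'}\le c_0$, then $\Ent_Qf\le2\sum_bQ(\Ent_bf)$ for all $f\ge0$.
\end{lemma}

The second is a version of the usual cut-width bound that allows unbounded couplings.

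\begin{lemma}\label{lem:cut}
Let $A\subseteq\T_n$ and $v\ge2+|A|+\sum_{e\in\cE(A)}J_e^2$. For every $\tau$, the measure $\mu_A^\tau$ satisfies~\eqref{eq:at} with constant at most $\exp\{Cv^{1-1/d}\log v\}$.
\end{lemma}
\begin{proof}
Both $\Ent_\mu f$ and $\mu(\Ent_xf)$ are infima of $\mu(f\log(f/g)-f+g)$, over positive constants $g$ and over positive functions $g$ not depending on $\sigma_x$, respectively. The integrand is nonnegative. So deleting edges of total weight $w=\sum|J_e|$ changes the constant in~\eqref{eq:at} by a factor of at most $e^{2\beta w}$. The constant of a product measure is at most the largest constant of its factors, and for a single spin it is one.

We cut the edges inside $A$ along coordinate hyperplanes. By Cauchy--Schwarz their total weight is at most $Cv$, and their weight in a box of side $m$ is at most $C(m^dv)^{1/2}$. Let $m_0=\lceil v^{1/d}\rceil$. If $m\le4m_0$, then among any $m/4$ or more parallel hyperplanes through such a box, one has weight at most
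\begin{equation}\label{eq:cutweight}
Cm^{d/2-1}v^{1/2}\le Cv^{1-1/d}\,.
\end{equation}

If $n\ge m_0$, divide the $n$ hyperplanes in each direction into groups of between $m_0$ and $2m_0$ consecutive ones, and cut the lightest in each group. The weight removed is at most $Cv/m_0\le Cv^{1-1/d}$. If $n<m_0$, cut the lightest hyperplane in each direction, whose weight obeys~\eqref{eq:cutweight} with $m=n$. In both cases the measure becomes a product over boxes of side at most $4m_0$. Now cut each box along the lightest hyperplane in the middle third of its longest side, and repeat. Each cut obeys~\eqref{eq:cutweight}, and only single sites remain after $C\log v$ rounds.
\end{proof}

\begin{proof}[Proof of \textup{(b)}$\Rightarrow$\textup{(c)}]
We may assume that $\eta<1$ and, by increasing $C_\eta$, that $k$ is large. Take $\ell=\lfloor k^\theta\rfloor$, with $\theta>0$ so small that $(20L)^{2d}\le k^{\eta/2}$. Take $p\ge5/\theta$ and let $v=k(9L)^d$. We claim that with probability at least $1-n^de^{-2k}$ there are connected sets $A_b$ of at most $v$ sites, with each site in at most $(3L)^d$ of them, such that
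\begin{equation}\label{eq:blocks}
\Ent_\mu f\le2\sum_b\mu\big(\Ent_{A_b}f\big)\qquad\text{for all }f\ge0\,.
\end{equation}

If $n<20L$, the single set $\T_n$ works. Otherwise we use the annealing representation. Call $x$ \emph{bad} if
\[
\psi_x:=\sum_{a\text{ rooted at }x}\|U_a\|_\infty>k^{-3}\,,
\]
and \emph{good} otherwise. By Lemma~\ref{lem:edge}, $\P(x\text{ is bad})\le Ck^3L\ell^{-p}\le1/k$. These events are independent for sites at mutual distance more than $2L$.

Group the bad sites into clusters by joining those at distance at most $2L$. In a cluster, choose a maximal subset with mutual distances more than $2L$. This subset is connected by steps of length at most $6L$. There are at most $n^d(e(13L)^d)^{\lceil k\rceil}$ sets of $\lceil k\rceil$ sites connected in this way. So with probability at least $1-n^de^{-2k}$, every cluster lies within distance $2L$ of a set of at most $k$ sites. Assume that this is the case.

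For each cluster, let the union of the boxes $\Lambda_L(x)$ over its sites be one \emph{block}. These blocks are disjoint. Let each remaining site be a block by itself. Let $A_b$ be the $L$-neighborhood of block $b$. These sets are connected and have the required size and overlap.

For bad $x$, the function $\Phi_x$ involves only one block. Hence $Q$, viewed as a measure on the product over blocks, satisfies the hypothesis of Lemma~\ref{lem:cmt} with
\[
\lambda_{bb'}=4\sum_{\text{good }x\in A_b\cap A_{b'}}\psi_x\,,\qquad\sum_{b'\ne b}\lambda_{bb'}\le4v(3L)^dk^{-3}\le c_0\,.
\]
Apply that lemma to $f(\sigma^T)$. The spins of $\sigma^T$ outside $A_b$ are determined by the coordinates of $\xi$ outside $b$. By Jensen's inequality, conditioning on less information can only increase the mean of the conditional entropy functional. Thus $Q(\Ent_bf(\sigma^T))\le\mu(\Ent_{A_b}f)$, which proves~\eqref{eq:blocks}.

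There are at most $n^de^{Cv}$ connected sets of at most $v$ sites. By a Chernoff bound, with probability at least $1-n^de^{-2k}$ all of them satisfy $\sum_{e\in\cE(A)}J_e^2\le C'v$. Lemma~\ref{lem:cut} and~\eqref{eq:blocks} then give
\[
\AT(\mu)\le2(3L)^d\exp\big\{Cv^{1-1/d}\log v\big\}\le\exp\big\{k^{1-1/d+\eta}\big\}\,.
\]
Linearizing~\eqref{eq:blocks} gives the same inequality for variances. For a unit vector $u$ it follows that
\[
\Var_\mu(u\cdot\sigma)\le2\sum_b|A_b|\sum_{x\in A_b}u_x^2\le2v(3L)^d\le k^{1+\eta}\,.
\]
The total failure probability is at most $2n^de^{-2k}\le e^{-k}$.
\end{proof}

\paragraph{From the dynamics back to the boundary:}
Statement (d) follows from~\eqref{eq:tmix} and (c), with $\eta<1/d$ and $k$ an arbitrarily large multiple of $\log n$. The implication (d)$\Rightarrow$(b) is the classical passage from temporal to spatial mixing; see~\cite{DSVW}. Let $n=10j$ and $t=j/(20d)$. Start the dynamics on $\T_n$ with $\tau$ on $\partial\Lambda_{2j}$ and a sample of $\mu^\tau_{\Lambda_{2j}}$ inside. Compare it with the copy in which the spins outside $\Lambda_{2j}$ are frozen, which is stationary. By~\eqref{eq:speed}, the two copies agree on $\Lambda_j$ at time $t$ except with probability $n^d3^{-j}$. If $\tmix\le\sqrt n$, we conclude that
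\[
\max_\tau\|\mu^\tau_{\Lambda_{2j}}-\mu\|_{\Lambda_j}\le n^d3^{-j}+2^{-\lfloor t/\sqrt n\rfloor}\,.
\]
This gives (b) and completes the proof of Theorem~\ref{thm:equiv}. \qed

\section{Proof of Proposition~\ref{prop:bethe}}
\label{sec:bethe}

We use a mean-square recursion along self-avoiding walks, in the spirit of Weitz~\cite{Weitz}. It rests on two elementary inequalities. The first is due to Enflo~\cite{Enflo} and is immediate from the Fourier--Walsh expansion. If $y$ has independent symmetric coordinates, $y^{(u)}$ is $y$ with coordinate $u$ negated, and $\Psi$ is a bounded map into Euclidean space, then
\begin{equation}\label{eq:enflo}
\E|\Psi(y)-\Psi(-y)|^2\le\sum_u\E|\Psi(y)-\Psi(y^{(u)})|^2\,.
\end{equation}

\begin{lemma}\label{lem:contract}
For $a,b\ge0$ and $z>0$, let $\phi(z)=\sqrt{(za+b)/(z+1)}$. Then for all real $y$,
\[
|\phi(ze^{2y})-\phi(ze^{-2y})|\le|\sqrt a-\sqrt b|\,\tanh|y|\,.
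\]
\end{lemma}
\begin{proof}
By symmetry we may assume $a>b$. With $x=(\phi-\sqrt b)/(\sqrt a-\sqrt b)\in(0,1)$ we have
\[
z=\frac{\phi^2-b}{a-\phi^2}=\frac x{1-x}\cdot\frac{\phi+\sqrt b}{\phi+\sqrt a}\,.
\]
Both factors increase with $z$, so $\log\frac x{1-x}$ is a $1$-Lipschitz function of $\log z$. Two numbers in $(0,1)$ whose log-odds differ by at most $4|y|$ differ by at most $\tanh|y|$.
\end{proof}

Fix $W$. A \emph{modification} of $\mu^W_{\Lambda_{2\ell}}$ is obtained by pinning a deterministic subset of $\Lambda_{2\ell}\setminus\Lambda_\ell$ to $+1$ and deleting a deterministic set of edges touching that subset. For an unpinned site $x\in\Lambda_{2\ell}\setminus\Lambda_\ell$, let $\nu^\pm$ be the law of the spins in $\Lambda_\ell$ given $\sigma_x=\pm1$ in the modified model. Set
\[
\Delta_x=\big|\sqrt{\nu^+}-\sqrt{\nu^-}\,\big|^2\le2\,,
\]
where the square roots are taken entrywise and $|\cdot|$ is the Euclidean norm.

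Suppose that all neighbors of $x$ lie in $\Lambda_{2\ell}\setminus\Lambda_\ell$. Conditioning on $\sigma_x=\pm1$ amounts to removing $x$ and adding the field $\pm y_u$ at each unpinned neighbor $u$, where $y_u=\beta J_{xu}$. So $\sqrt{\nu^\pm}=\Psi(\pm y)$ for a function $\Psi$ determined by the rest of the disorder.

Let $\Delta'_u$ be the analogue of $\Delta_x$ at $u$, in the modification where also $x$ is pinned and the edge $xu$ is deleted. It does not depend on $J_{xu}$. The laws $\Psi(y)^2$ and $\Psi(y^{(u)})^2$ are mixtures of the two laws that define $\Delta_u'$, with odds $ze^{2y_u}$ and $ze^{-2y_u}$ for some $z>0$. By~\eqref{eq:enflo} and Lemma~\ref{lem:contract},
\[
\E\Delta_x\le\vartheta\sum_u\E\Delta'_u\,,\qquad\vartheta=\E\tanh^2(\beta J)\,.
\]
Start from a site $x$ with $\|x\|_\infty=\lfloor3\ell/2\rfloor$ and iterate $m=\lfloor\ell/2\rfloor-1$ times. Visited sites are pinned, so they are never visited again. Hence $\E\Delta_x\le2c_m\vartheta^m$ in every modification, where $c_m=\kappa^{m+o(m)}$ is the number of self-avoiding walks of length $m$.

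Now pin the sites with $\|x\|_\infty=\lfloor3\ell/2\rfloor$ one at a time. Pinning $x$ changes the law on $\Lambda_\ell$ by at most $\sqrt{\Delta_x}$ in total variation. When all these sites are pinned, that law no longer depends on $W$. Therefore
\[
\eps_\beta(\ell)\le C\ell^{d-1}\big(c_m\vartheta^m\big)^{1/2}\,.
\]
The quantity $\vartheta$ is continuous and nondecreasing in $\beta$. So~\eqref{eq:bethe} implies (a) for some $\beta_0>\beta$. \qed

\section{Lower bounds in the Griffiths phase}
\label{sec:lower}

We now prove Theorem~\ref{thm:lower}, whose hypotheses we assume throughout. Let $v=|\Lambda_m|$ and $\cM=\sum_{x\in\Lambda_m}\sigma_x$. We use the following surface-order large deviation bound. For every inverse temperature above $\beta_c$ there is $c>0$ such that, for large $m$, the Ising ferromagnet on $\Lambda_m$ with free boundary conditions gives probability at most $\exp(-cm^{d-1})$ to the event
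\[
\mathcal A=\{|\cM|\le cv\}\,.
\]
See~\cite{CCS,CGMS} for $d=2$, and~\cite{Pisztora} together with~\cite{Bodineau} for $d\ge3$.

\begin{lemma}\label{lem:droplet}
There are $c,C>0$ such that the following holds for large $m$. Let $\rho_m=\exp(-Cm^d\log m)$ and $j=\lceil\rho_m^{-2}\rceil$. Then the event
\[
\mathcal F_m=\Big\{\max_\tau\mu^\tau_{\Lambda_{2j}}(\mathcal A)\le Ce^{-cm^{d-1}}\Big\}
\]
has probability at least $\rho_m/2$.
\end{lemma}
\begin{proof}
There is $a>\beta_c/\beta$ with $\P(|J-a|\le u)\ge u/C$ for all $u\in(0,1]$. To find it, take a compact interval of positive mass above $\beta_c/\beta$, and halve it repeatedly, keeping the heavier half. Let $c$ be the constant above for inverse temperature $\beta a$. With probability at least $(Cv)^{-dv}$, all couplings inside $\Lambda_m$ are within $1/v$ of $a$. The free measure on $\Lambda_m$ then gives $\mathcal A$ probability at most $e^{2\beta d}e^{-cm^{d-1}}$.

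Condition on all the disorder except the signs $\varsigma$ of the couplings between $\Lambda_m$ and its complement. Let $\mu_\varsigma$ and $Z_\varsigma$ be the Gibbs measure and partition function on $\Lambda_{2j}$ with plus boundary condition. The sum $\sum_\varsigma\prod_e\exp(\beta\varsigma_e|J_e|\sigma_e)$ does not depend on the spins. So the marginal of $\sum_\varsigma Z_\varsigma\mu_\varsigma/\sum_\varsigma Z_\varsigma$ on $\Lambda_m$ is the free measure. At least one choice of $\varsigma$ therefore has $\mu_\varsigma(\mathcal A)\le e^{2\beta d}e^{-cm^{d-1}}$, and this choice has conditional probability at least $2^{-Cm^{d-1}}$.

Thus $\mu^+_{\Lambda_{2j}}(\mathcal A)\le e^{2\beta d}e^{-cm^{d-1}}$ with probability at least $\rho_m$. By Theorem~\ref{thm:equiv}(b) and Markov's inequality,
\[
\P\Big(\max_\tau D_j(\tau)>e^{-cm^{d-1}}\Big)\le e^{cm^{d-1}}/j\le\rho_m/2\,.\qedhere
\]
\end{proof}

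Let $f=\sgn\cM$. Since $v$ is odd, one spin flip can change $f$ only when $|\cM|=1$. On $\mathcal F_m$, both on the torus and on $\Z^d$, we therefore have
\begin{equation}\label{eq:slow}
\mu(|\cM|)\ge cv/2\,,\qquad\mathcal D(f):=\sum_x\mu(\Var_xf)\le Cve^{-cm^{d-1}}\,.
\end{equation}
By spin-flip symmetry, $f$ and all the spins have mean zero.

\subsection{The covariance matrix and the mixing time}
Take $m=\lfloor(\log n)^{1/d}/\log\log n\rfloor$, so that $1/\rho_m$ and $j$ are $n^{o(1)}$. The event $\mathcal F_m$ depends only on $\omega_{\Lambda_{2j}}$, so the torus carries $n^{d-o(1)}$ independent translates of it. With probability tending to one, one of them occurs. By~\eqref{eq:slow},
\[
\|\cov(\mu)\|_{\op}\ge\frac{\Var_\mu\cM}v\ge\frac{c^2v}4=(\log n)^{1-o(1)}\,.
\]
Since $\Var_\mu f=1$, the spectral gap $\lambda$ is at most $\mathcal D(f)\le\exp\{-(\log n)^{1-1/d-o(1)}\}$. The bounds $\AT(\mu)\ge1/\lambda$ and $\tmix\ge(\log2)/\lambda$ finish the proof of the first claim.

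\subsection{The autocorrelation}
Let $\mathsf P_t$ be the semigroup of the dynamics on $L^2(\mu_\infty)$. The spectral theorem gives $\|f-\mathsf P_{t/2}f\|_2^2\le t\mathcal D(f)$. Take $m=\lceil C'(\log t)^{1/(d-1)}\rceil$ with $C'$ large. On $\mathcal F_m$, by~\eqref{eq:slow},
\[
\|\mathsf P_{t/2}\cM\|_2\ge\mu_\infty\big(\cM\,\mathsf P_{t/2}f\big)\ge\mu_\infty(|\cM|)-v\sqrt{t\mathcal D(f)}\ge cv/4\,.
\]
On the other hand, Cauchy--Schwarz and translation invariance give $\E\|\mathsf P_{t/2}\cM\|_2^2\le v^2q(t)$. Therefore
\[
q(t)\ge\frac{c^2\rho_m}{32}\ge\exp\big\{-C(\log t)^{d/(d-1)}\log\log t\big\}\,,
\]
which completes the proof of Theorem~\ref{thm:lower}. \qed

\begin{thebibliography}{ACC+98}
\small

\bibitem[ACC+98]{ACCMM} K.~S. Alexander, F.~Cesi, L.~Chayes, C.~Maes and F.~Martinelli, \emph{Convergence to equilibrium of random Ising models in the Griffiths phase}, J. Stat. Phys. \textbf{92} (1998).

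\bibitem[vdB97]{vdB} J.~van den Berg, \emph{A constructive mixing condition for 2-D Gibbs measures with random interactions}, Ann. Probab. \textbf{25} (1997).

\bibitem[Bod05]{Bodineau} T.~Bodineau, \emph{Slab percolation for the Ising model}, Probab. Theory Related Fields \textbf{132} (2005); and \emph{Translation invariant Gibbs states for the Ising model}, ibid. \textbf{135} (2006).

\bibitem[CvE95]{CvE} M.~Campanino and A.~C.~D. van Enter, \emph{Weak versus strong uniqueness of Gibbs measures: a regular short-range example}, J. Phys. A \textbf{28} (1995).

\bibitem[CMT15]{CMT} P.~Caputo, G.~Menz and P.~Tetali, \emph{Approximate tensorization of entropy at high temperature}, Ann. Fac. Sci. Toulouse Math. \textbf{24} (2015), arXiv:1405.0608.

\bibitem[CGMS96]{CGMS} F.~Cesi, G.~Guadagni, F.~Martinelli and R.~H. Schonmann, \emph{On the two-dimensional stochastic Ising model in the phase coexistence region near the critical point}, J. Stat. Phys. \textbf{85} (1996).

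\bibitem[CMM97a]{CMM1} F.~Cesi, C.~Maes and F.~Martinelli, \emph{Relaxation of disordered magnets in the Griffiths' regime}, Comm. Math. Phys. \textbf{188} (1997).

\bibitem[CMM97b]{CMM2} F.~Cesi, C.~Maes and F.~Martinelli, \emph{Relaxation to equilibrium for two dimensional disordered Ising systems in the Griffiths phase}, Comm. Math. Phys. \textbf{189} (1997).

\bibitem[CCS87]{CCS} J.~T. Chayes, L.~Chayes and R.~H. Schonmann, \emph{Exponential decay of connectivities in the two-dimensional Ising model}, J. Stat. Phys. \textbf{49} (1987).

\bibitem[DSG99]{DG} E.~De Santis and A.~Gandolfi, \emph{Bond percolation in frustrated systems}, Ann. Probab. \textbf{27} (1999).

\bibitem[DRS88]{DRS} D.~Dhar, M.~Randeria and J.~P. Sethna, \emph{Griffiths singularities in the dynamics of disordered Ising models}, Europhys. Lett. \textbf{5} (1988).

\bibitem[DSVW04]{DSVW} M.~Dyer, A.~Sinclair, E.~Vigoda and D.~Weitz, \emph{Mixing in time and space for lattice spin systems: a combinatorial view}, Random Structures Algorithms \textbf{24} (2004).

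\bibitem[EEGP23]{EEGP} A.~El Alaoui, R.~Eldan, R.~Gheissari and A.~Piana, \emph{Fast relaxation of the random field Ising dynamics}, arXiv:2311.06171.

\bibitem[EG22]{EG} A.~El Alaoui and J.~Gaitonde, \emph{Bounds on the covariance matrix of the Sherrington--Kirkpatrick model}, arXiv preprint, December 2022.

\bibitem[Enf69]{Enflo} P.~Enflo, \emph{On the nonexistence of uniform homeomorphisms between $L_p$-spaces}, Ark. Mat. \textbf{8} (1969).

\bibitem[vEF85]{vEF} A.~C.~D. van Enter and J.~Fr\"ohlich, \emph{Absence of symmetry breaking for $N$-vector spin glass models in two dimensions}, Comm. Math. Phys. \textbf{98} (1985).

\bibitem[FI84]{FI} J.~Fr\"ohlich and J.~Z. Imbrie, \emph{Improved perturbation expansion for disordered systems: beating Griffiths singularities}, Comm. Math. Phys. \textbf{96} (1984).

\bibitem[FSS76]{FSS} J.~Fr\"ohlich, B.~Simon and T.~Spencer, \emph{Infrared bounds, phase transitions and continuous symmetry breaking}, Comm. Math. Phys. \textbf{50} (1976).

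\bibitem[FZ87]{FZ} J.~Fr\"ohlich and B.~Zegarli\'nski, \emph{The high-temperature phase of long-range spin glasses}, Comm. Math. Phys. \textbf{110} (1987).

\bibitem[GNS93]{GNS} A.~Gandolfi, C.~M. Newman and D.~L. Stein, \emph{Exotic states in long-range spin glasses}, Comm. Math. Phys. \textbf{157} (1993).

\bibitem[GZ96]{GZ} A.~Guionnet and B.~Zegarli\'nski, \emph{Decay to equilibrium in random spin systems on a lattice}, Comm. Math. Phys. \textbf{181} (1996).

\bibitem[MKS26]{MKS} R.~Ma, V.~Khemani and S.~Sang, PRX Quantum \textbf{7} (2026), 033052.

\bibitem[Nea01]{Neal} R.~M. Neal, \emph{Annealed importance sampling}, Stat. Comput. \textbf{11} (2001).

\bibitem[New94]{Newman} C.~M. Newman, \emph{Disordered Ising systems and random cluster representations}, in Probability and Phase Transition, Kluwer, 1994.

\bibitem[Ope26]{OAI} OpenAI, \emph{A spectral gap throughout the high-temperature Sherrington--Kirkpatrick phase}, preprint, September 2026, \url{github.com/openai/math}.

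\bibitem[Pis96]{Pisztora} A.~Pisztora, \emph{Surface order large deviations for Ising, Potts and percolation models}, Probab. Theory Related Fields \textbf{104} (1996).

\bibitem[PY97]{PY} J.~Pitman and M.~Yor, \emph{The two-parameter Poisson--Dirichlet distribution derived from a stable subordinator}, Ann. Probab. \textbf{25} (1997).

\bibitem[RSP85]{RSP} M.~Randeria, J.~P. Sethna and R.~G. Palmer, \emph{Low-frequency relaxation in Ising spin-glasses}, Phys. Rev. Lett. \textbf{54} (1985).

\bibitem[Wei06]{Weitz} D.~Weitz, \emph{Counting independent sets up to the tree threshold}, Proc. 38th ACM Symposium on Theory of Computing, 2006.

\bibitem[Wid71]{Widman} K.-O. Widman, \emph{H\"older continuity of solutions of elliptic systems}, Manuscripta Math. \textbf{5} (1971).

\bibitem[YK26]{YK} C.~Yin and V.~Khemani, \emph{Fast mixing and thermal phases from strong decay of correlations}, arXiv:2611.17433.

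\end{thebibliography}

\end{document}
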